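\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\GL}{GL}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ov}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem*{highrank}{High Pr\"ufer Rank Theorem}
\newtheorem*{smallclass}{Small Class Theorem}
\newtheorem*{oddtype}{Odd Type Corollary}
\newtheorem*{linearity}{Linearity Theorem}
\newenvironment{verification}{\begin{proof}[Verification]}{\end{proof}}

\title{Small Conjugacy Classes in Simple Groups\\ of Finite Morley Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cherlin--Zilber conjecture predicts that infinite simple groups of finite Morley rank are algebraic. In odd type, the identification theorems for large groups assume that suitable proper sections are already algebraic. We prove an identification theorem with no inductive hypothesis. Let $G$ be simple of sufficiently large rank $N$, and suppose that the centralizer of some nontrivial connected subgroup has corank at most $N^{21/40}$. Then $G$ is definably linear, and if it contains an involution it is a classical algebraic group. Such a corank is never less than $\sqrt N-1$, and it is of order $\sqrt N$ for root subgroups of classical groups over fields of bounded rank. The proof extracts a projective geometry from the growth of the subgroups generated by generic conjugates.
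\end{abstract}

\section{Introduction}

The algebraicity conjecture of Cherlin and Zilber asserts that an infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field. It is known for groups containing an infinite elementary abelian $2$-subgroup \cite{ABC}. The remaining groups have either \emph{odd type}, with a nontrivial divisible Sylow$^\circ$ $2$-subgroup, or \emph{degenerate type}, with no involutions.

Large groups of odd type have been treated by induction. A \emph{$K^*$-group} is one whose proper infinite definable simple sections are algebraic. Borovik, Burdges and Nesin \cite{BBN} reduced the uniqueness case for such groups to a minimal simple configuration, which was eliminated in \cite{BCJ}. This was one of the last steps toward the following result \cite{Bu}.

\begin{highrank}
A simple $K^*$-group of finite Morley rank and odd type with Pr\"ufer $2$-rank at least $3$ is algebraic.
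\end{highrank}

One would like to recognize the large groups without first understanding the small ones, as has been done in even type. Later work weakens the inductive hypothesis but does not remove it. Burdges and Cherlin allow degenerate sections, at the price of a hypothesis on the actions of $2$-tori and of a strongly embedded alternative; see \cite{Ch24}. The recent identification theorem of Berkman and Borovik \cite{BB26} assumes that certain subgroups containing a maximal torus have only algebraic simple sections.

In this paper we measure largeness by the size of a conjugacy class, and assume nothing about proper sections. A group is \emph{definably linear} if it embeds definably in $\GL_n(K)$ for an interpretable field $K$.

\begin{smallclass}
There is an absolute constant $N_0$ with the following property. Let $G$ be a simple group of finite Morley rank $N\geq N_0$. Suppose that $G$ has a nontrivial connected definable subgroup $R$ with
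\[ \rk G-\rk C_G(R)\leq N^{21/40}. \]
Then the following hold.
\begin{enumerate}
\item $G$ is definably linear over an algebraically closed field $K$.
\item If $G$ contains an involution, or $K$ has positive characteristic, then $G$ is a classical algebraic group over $K$.
\end{enumerate}
\end{smallclass}

The corank $\omega=\rk G-\rk C_G(R)$ always satisfies $N\leq\omega(\omega+1)$; see \S\ref{sec:deduction}. For a long root subgroup of a classical group over a field of Morley rank $f$ we have $\omega\leq3\sqrt{fN}$. Thus the hypothesis holds in every classical group whose Lie rank is large compared with $f$. The exponent $21/40$ is simply what the proof gives.

\begin{oddtype}
Let $G$ be a nonalgebraic simple group of odd type and Morley rank $N\geq N_0$. Then the centralizer of every nontrivial $2$-torus has corank greater than $N^{21/40}$. The centralizer of every involution which inverts an element of infinite order has corank greater than $\frac12N^{21/40}$.
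\end{oddtype}

These results do not settle the generic case in full, since we do not show that high Pr\"ufer rank produces a small class. Nor do we exclude linear groups of degenerate type in characteristic zero.

The Small Class Theorem follows from a statement about generation. Call an infinite transitive definable $G$-set \emph{virtually primitive} if the only invariant definable equivalence relation on it with infinite classes is the one with a single class.

\begin{linearity}
Let $G$ be an infinite simple group of finite Morley rank, $R$ a nontrivial connected definable subgroup, and $X$ a virtually primitive $G$-set. Let $\kappa\geq1$ and $b\geq10^{15}\kappa^9$ be integers. Suppose that
\begin{enumerate}
\item $\rk X\leq\kappa b$ and $\rk G/N_G(R)\leq\kappa b$;
\item the subgroup generated by $b$ independent generic conjugates of $R$ has no generic orbit on $X$.
\end{enumerate}
Then $G$ is definably linear.
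\end{linearity}

The proof uses no Sylow theory. In \S\ref{sec:closed} we show that the subgroups generated by generic conjugates of $R$ have orbits of linearly growing rank. After passing to suitable closures, the growth becomes exactly linear. In \S\ref{sec:trans} we attach abelian groups of translations to the resulting geometry. In \S\ref{sec:proof} we assemble them into a module whose enveloping ring has finite rank.

The closest earlier work in finite Morley rank is the pseudoreflection theorem of Berkman and Borovik \cite{BB12}, where a module is given in advance. For the known simple groups, the link between small classes and generation by conjugates is studied in \cite{GS}. Our Lemma~\ref{growth} is modelled on Palatini's lemma on secant varieties \cite{Za}. Obtaining an abelian group from commuting equivalence relations is a classical device \cite{Gu}. The passage from a geometry of linear growth to a vector space is in the spirit of Hrushovski's work on locally modular regular types \cite{Hr}.

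\section{Background}

Our references are \cite{BN} for groups and \cite{Po87} for forking. We work in a saturated elementary extension, with imaginaries. The hypotheses of our theorems pass to this extension, and definable linearity passes back. Morley rank is definable and additive, and $\rk(a/F)$ denotes the rank of the type of $a$ over $F$.

\subsection{Generic types and germs}

We identify parallel stationary types with each other and with their canonical base. Definable subgroups and homomorphisms are identified with their canonical parameters. A \emph{generic} realization of a stationary type is chosen independent from everything introduced before it. A \emph{generic set} is a finite set of independent generic realizations. We write $gu$ for the conjugate $gug^{-1}$ of a subgroup $u$.

By compactness, a canonical construction carried out on the realizations of a complete type is uniformly definable there. This applies, for example, to the subgroup generated by finitely many connected subgroups, which is definable by Zilber's indecomposability theorem. A definable homomorphism given generically on a connected group extends uniquely to the whole group.

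Some abelian groups below, such as groups of germs or of definable homomorphisms, are directed unions of definable sets. The stabilizer of a stationary type in such a group is a definable subgroup.

\begin{fact}\label{generic}
Let $(H_a)$ be a definable family of subgroups, indexed by the realizations of a stationary type.
\begin{enumerate}
\item The intersection of the $H_a$ is definable. It is unchanged if $a$ is required to be generic over a given small set.
\item If the $H_a$ are connected, the same holds for the subgroup they generate. In an abelian group which is a union of definable sets, this remains true provided that the sufficiently generic $H_a$ lie in one definable subgroup.
\item Let $G$ be simple, and let $p$ be a conjugation-invariant stationary type of nontrivial elements. A definable subgroup containing a generic realization of $p$ equals $G$.
\end{enumerate}
\end{fact}

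\begin{proof}
In (1) and (2) the group stabilizes along a Morley sequence, and two Morley sequences may be compared with a third which is independent from both. In (3), the smallest definable subgroup containing a generic realization of $p$ is normal.
\end{proof}

\begin{fact}[Hrushovski; see {\cite[Chapter 5]{Po87}}]\label{chunk}
Let $p$ be a stationary type and $q$ a stationary type of germs of permutations of $p$. Suppose that $q$ is closed under inversion, and that two independent realizations of $q$ commute and have product realizing $q$. Suppose also that, for independent $v\models q$ and $x\models p$, the points $x$ and $vx$ are independent and determine $v$. Then $q$ is the generic type of a connected definable abelian group. This group acts regularly on a definable set whose generic type is identified with $p$.
\end{fact}

\subsection{Rings and linear groups}

\begin{fact}[\cite{BR,Ch78}]\label{rings}
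Let $I$ be a ring of finite Morley rank, not necessarily unital, whose additive group is connected. Its Jacobson radical $J$ is definable and nilpotent, and $I/J$ is a finite product of matrix rings over definable algebraically closed fields.
\end{fact}

\begin{fact}[\cite{Po01}; \cite{BoBu}, see also \cite{DW}]\label{linear}
Let $K$ be a field of finite Morley rank, and let $G$ be an infinite simple definable subgroup of $\GL_n(K)$. If $K$ has positive characteristic, then $G$ is definably isomorphic to an algebraic group over $K$. If $K$ has characteristic zero, then $G$ is Zariski closed or has no involutions.
\end{fact}

\section{Closed subgroups}\label{sec:closed}

From here until \S\ref{sec:deduction} we assume the hypotheses of the Linearity Theorem, with the necessary parameters named. For a set $A$ of conjugates of $R$, let $H_A$ be the subgroup they generate.

We begin with a general growth estimate.

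\begin{lemma}\label{growth}
Let $p$ and $q$ be stationary types, let $n=\rk p$, and let $s\geq 2$. For each generic set $A$ of at most $s$ realizations of $q$, let $f_A$ be a function on the generic realizations of $p$, depending definably on $A$. Assume the following.
\begin{itemize}
\item[(a)] If $A\subseteq A'$, then $f_{A'}(x)$ is a function of $A'$ and $f_A(x)$.
\item[(b)] If $x,x'\models p$, and $f_A(x)=f_A(x')$ for an $s$-element set $A$ generic over $(x,x')$, then $x'\in\acl(x)$.
\end{itemize}
Put $\ell(k)=\rk(x/A,f_A(x))$, where $|A|=k$. Then $\ell(k)\leq2kn/s$ whenever $2\leq2k\leq s$ and $4kn<s^2$.
\end{lemma}

\begin{proof}
Let $x,A,A'$ be independent, with $|A|=k$ and $|A'|=j\leq s$. Put
\[ \pi(A')=\stp\bigl(x/A,A',f_A(x),f_{A'}(x)\bigr),\qquad g(j)=\rk\pi(A'). \]
The function $g$ is nondecreasing and is bounded by $\ell(k)$. We claim that $g(j)=g(j+1)$ forces $g(j)=0$.

Suppose $g(j)=g(j+1)$. Then $\pi(A')$ is parallel to $\pi(A'\cup\{a\})$ for generic $a$. So its canonical base $z$ is unchanged when one element of $A'$ is replaced by a new generic element. After $j$ replacements we reach a set $A''$ independent from $A'$ over $(A,x)$. Hence
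\[ z\in\acl(A,A',x)\cap\acl(A,A'',x)=\acl(A,x). \]
Let $x'$ be a generic realization of $\pi(A')$. Then $f_{A'}(x')=f_{A'}(x)$, and $A'$ is generic over $(x,x')$. By (a) and (b) we have $x'\in\acl(x)$, so $g(j)=0$.

Thus $g$ increases strictly once it is positive, and
\[ g(j)\leq\max\{0,\ \ell(k)-(s-j)\}. \]
Suppose $j+k\leq s$. Over $(A,A')$, the element $f_{A\cup A'}(x)$ is a function of $f_A(x)$, and also of $f_{A'}(x)$. Additivity of rank therefore gives
\[ \ell(j+k)\geq\ell(j)+\ell(k)-g(j)\geq\ell(j)+\min\{\ell(k),s-j\}. \]
Summing over the multiples $j$ of $k$ with $0\leq j\leq s/2$, we obtain
\[ n\geq\frac{s}{2k}\min\{\ell(k),s/2\}. \]
As $4kn<s^2$, the minimum is $\ell(k)$.
\end{proof}

For a connected definable subgroup $H$, let $o(H)$ be the rank of the $H$-orbit of a generic point of $X$. Put
\[ \ov H=\{g\in G: gx\in Hx\text{ for $x$ generic over $g$ and $H$}\}^\circ. \]
This is a definable subgroup containing $H$. It increases with $H$, and $o(\ov H)=o(H)$.

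If $H\leq H'$ and $o(H)=o(H')$, then $\ov H=\ov{H'}$. Indeed, an $H'$-orbit has degree one, so it contains at most one $H$-orbit of its own rank. Call $H$ \emph{closed} if $H=\ov H$. Each $\ov H$ is closed, and so is the connected component of an intersection of closed subgroups.

For $l\geq0$ define
\[ H^{[l]}=\Bigl(\bigcap_A\ov{\gen{H,H_A}}\Bigr)^\circ, \]
where $A$ runs over the generic $l$-element sets of conjugates of $R$. The group $H^{[l]}$ is closed and contains $H$. The operation increases with $H$ and with $l$, and commutes with conjugation. It is idempotent, because $\gen{H^{[l]},H_A}\leq\ov{\gen{H,H_A}}$. Fact~\ref{generic} also gives the following, for connected $J$.
\begin{equation}\label{absorb}
\text{If $J\leq\gen{H,H_A}^{[l]}$ with $A$ generic over $(J,H)$, then $J\leq H^{[l+|A|]}$.}
\end{equation}

Put $s=\lfloor b/(30\kappa)\rfloor\geq b/(40\kappa)$ and $h=4000\kappa^2$.

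\begin{lemma}\label{choice}
There is an $l\leq b/2$ with $R^{[l]}=R^{[l+s]}$ such that, for every generic set $A$ with $1\leq|A|\leq h$,
\[ o(H_A^{[l]})\leq6\kappa h\qquad\text{and}\qquad H_A^{[l]}=H_A^{[l+(6\kappa+1)h]}. \]
\end{lemma}

\begin{proof}
Fix $l\leq b/2$. We apply Lemma~\ref{growth} to $X$, with $\lfloor b/2\rfloor$ in place of $s$, taking $f_A(x)$ to be the $H_A^{[l]}$-orbit of $x$.

To check (b), note that ``$f_A(x)=f_A(x')$ for generic $A$'' defines a $G$-invariant equivalence relation on $X$. If its classes were infinite, it would have just one class, and $H_A^{[l]}$ would have a generic orbit. But $H_A^{[l]}\leq\ov{H_{A'}}$ for a generic set $A'$ of size at most $b$, so this is impossible. We obtain
\[ o(H_A^{[l]})\leq6\kappa|A|\qquad(1\leq|A|\leq h,\ l\leq b/2). \]

The function $o(R^{[l]})$ is nondecreasing and takes at most $6\kappa+1$ values. It is therefore constant on an interval $[l_0,l_0+2s]$ within $[0,b/2]$. Since the groups $R^{[l]}$ are closed and nested, they coincide on that interval.

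Now sum $o(H_A^{[l]})$ over the sizes $|A|=1,\ldots,h$. The sum is nondecreasing in $l$ and is at most $6\kappa h^2$. Our bound on $b$ gives $s\geq(6\kappa h^2+1)(6\kappa+1)h$. So the sum is constant on some subinterval of $[l_0,l_0+s]$ of length $(6\kappa+1)h$. Take $l$ to be its left endpoint.
\end{proof}

Fix this $l$. Let $W$ be the conjugacy class of $R^{[l]}$. Its members are nontrivial proper connected subgroups, and $\rk W\leq\kappa b$. Write
\[ H\vee H'=\gen{H,H'}^{[l]},\qquad H\wedge H'=(H\cap H')^\circ. \]
The join is associative. A set $A\subseteq W$ occurring in a join stands for the join of its members. If $A$ is generic, this join is $H_{\tilde A}^{[l]}$ for a generic set $\tilde A$ of conjugates of $R$ lying over $A$.

\begin{lemma}\label{meet}
Let $I,A,A'$ be disjoint sets whose union is a generic subset of $W$. Suppose that $I\neq\emptyset$, $|I\cup A|\leq h$ and $|A'|\leq h$. Then
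\[ (I\vee A)\wedge(I\vee A')=\textstyle\bigvee I. \]
\end{lemma}

\begin{proof}
Let $J(A')$ be the left side, and now let $A'$ grow. The groups $J(A')$ are closed and increasing, and $o(J(A'))\leq6\kappa h$. So for some size $j$ with $h\leq j\leq(6\kappa+1)h$, adding a generic element to $A'$ does not change $J(A')$.

Replacing the elements of $A'$ one at a time, as in Lemma~\ref{growth}, shows that $J(A')\in\acl(I,A)$. Thus $A'$ is generic over $J(A')$ and $I$. By \eqref{absorb} and Lemma~\ref{choice},
\[ J(A')\leq H_{\tilde I}^{[l+j]}=H_{\tilde I}^{[l]}=\textstyle\bigvee I. \]
This inclusion then holds for smaller $A'$, and the reverse inclusion is clear.
\end{proof}

For a generic set $A\cup\{u\}\subseteq W$ with $|A|=k$, put $q(k)=\rk(u/A,A\vee u)$.

\begin{lemma}\label{exact}
There are $e\geq1$ and $1\leq m\leq h/2$ with $q(m+k)=q(m)+ek$ for $0\leq k\leq10$.
\end{lemma}

\begin{proof}
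Apply Lemma~\ref{growth} to $W$, with $f_A(u)=A\vee u$. Suppose $A\vee u=A\vee u'$, where $|A|=s$ and $A$ is generic over $(u,u')$. By \eqref{absorb} and the equality $R^{[l+s]}=R^{[l]}$, we have $u'\leq u$. Hence $u'=u$, which proves (b). We obtain $q(k)\leq80\kappa^2k$ for $k\leq h$.

Let $A\cup\{a,a',u\}$ be generic, with $|A|=j$. Put
\[ e(j)=q(j+1)-q(j)=\rk(A\vee u/A,a,A\vee a\vee u). \]
If $j+2\leq h$, Lemma~\ref{meet} shows that $A\vee u$ is determined by $A\vee a\vee u$ together with $A\vee a'\vee u$. It follows that $e(j)\leq e(j+1)$.

Also $e(0)\geq1$. Indeed, $a\vee ru=a\vee u$ for $r\in a$. If the orbit of $u$ under the connected group $a$ were finite, then $N_G(u)$ would contain a generic member of $W$, and so would equal $G$.

For $1\leq j\leq h/2$ we have $je(j)\leq q(2j)$, so $e(j)\leq160\kappa^2$. Two consecutive terms of the sequence $e(1),e(11),\ldots,e(1+1600\kappa^2)$ must therefore agree.
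\end{proof}

\section{Translation analysis}\label{sec:trans}

Fix a generic set $B\subseteq W$ of size $m$, and add it to the parameters. A \emph{point} is a subgroup $B\vee u$, with $u\in W$ generic. The points realize a single stationary type. A \emph{flat} $\alpha$ of size $|\alpha|=k\geq1$ is a join of $k$ independent points. No argument below requires a join of more than ten independent points.

If the point $t$ is independent from $\alpha$, the \emph{leaf} of $t$ along $\alpha$ is
\[ L(t|\alpha)=\stp(t/\alpha,\alpha\vee t). \]
Its realizations $t'$ satisfy $\alpha\vee t'=\alpha\vee t$. Lemmas~\ref{meet} and~\ref{exact} now read as follows.
\begin{itemize}
\item[(M)] If $\alpha,\beta,\gamma$ are independent flats, then $(\alpha\vee\beta)\wedge(\alpha\vee\gamma)=\alpha$.
\item[(E)] The leaf $L(t|\alpha)$ has rank $e|\alpha|$.
\end{itemize}

\begin{lemma}\label{product}
Let $t,\alpha,\gamma$ be independent, and let $p$ be generic in $L(t|\alpha\vee\gamma)$. Then
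\[ x=(p\vee\gamma)\wedge(t\vee\alpha),\qquad y=(p\vee\alpha)\wedge(t\vee\gamma) \]
are independent generic realizations of $L(t|\alpha)$ and $L(t|\gamma)$. Moreover
\[ x\vee\gamma=p\vee\gamma,\qquad y\vee\alpha=p\vee\alpha,\qquad p=(x\vee\gamma)\wedge(y\vee\alpha). \]
\end{lemma}

\begin{proof}
Start instead with $x$ generic in $L(t|\alpha)$, and take $p$ generic in $L(x|\gamma)$. The point $x$ is independent from $(\alpha,\gamma)$, so (M) gives
\[ x=(x\vee\alpha)\wedge(x\vee\gamma)=(t\vee\alpha)\wedge(p\vee\gamma). \]
Hence $p$ has rank $e|\alpha|+e|\gamma|$ over $(t,\alpha,\gamma)$. It realizes $L(t|\alpha\vee\gamma)$, and by (E) it does so generically. By symmetry the assertions about $y$ hold too. Applying (M) to $p$ gives the last formula, and a comparison of ranks shows that $x$ and $y$ are independent.
\end{proof}

We call $x$ the \emph{projection of $p$ along $\gamma$}, and write $p=x+y$. By (M), projecting successively along two independent flats is the same as projecting along their join. So this sum is associative and commutative for three independent flats.

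Now fix independent $t$ and $\alpha$, with $|\alpha|\leq6$. Put $L=L(t|\alpha)$ and $F=\acl(\alpha,\alpha\vee t)$. Let $a$ be a generic point, and let $a'$ be a realization of $L(a|\alpha)$ such that $(a,a')$ is independent from $t$ over $\alpha$. Thus $\alpha\vee a'=\alpha\vee a$. For $p$ generic in $L(t|\alpha\vee a)$, call
\[ \Sigma=\stp(p/F,\alpha\vee a,\alpha\vee p) \]
a \emph{level}. By Lemma~\ref{product}, the projection $\pi_a(p)=(p\vee a)\wedge(\alpha\vee t)$ is a generic bijection from $\Sigma$ to $L$. The same holds for $\pi_{a'}$. We obtain a germ of a permutation of $L$,
\[ \theta(a,a',\Sigma)=\pi_{a'}\pi_a^{-1}. \]
Its data are independent from $t$ over $F$, so it may be evaluated at $t$.

Call this germ \emph{elementary} if $a'$ is generic in $L(a|\alpha)$. The elementary germs realize a stationary type over $F$, which is closed under inversion. Every $\theta(a,a',\Sigma)$ is a product of two elementary germs, since for generic $a''$ in the leaf we have
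\begin{equation}\label{cocycle}
\theta(a,a',\Sigma)=\theta(a'',a',\Sigma)\,\theta(a,a'',\Sigma).
\end{equation}

\begin{lemma}\label{commute}
Independent elementary germs commute.
\end{lemma}

\begin{proof}
Let $\theta_i=\theta(a_i,a_i',\Sigma_i)$ for $i=1,2$, with independent data. Put $y_i=\pi_{a_i}^{-1}(t)$ and $y_i'=\pi_{a_i'}^{-1}(t)$. These are generic in $L(t|a_i)$ and $L(t|a_i')$ respectively. For generic $x$ in $L$, the value $\theta_ix$ is characterized by $x+y_i=\theta_ix+y_i'$. Therefore
\[ x+y_1+y_2=\theta_1x+y_1'+y_2=\theta_2\theta_1x+y_1'+y_2'. \]
By symmetry this also equals $\theta_1\theta_2x+y_1'+y_2'$. Now project along $a_1'\vee a_2'$.
\end{proof}

\begin{proposition}\label{groups}
There is a canonical stationary type $D_\alpha$ of realizations of $L(t|\alpha)$, of which $t$ is a generic realization over its canonical base. There is also a connected abelian group $V_\alpha$, defined over $(\alpha,D_\alpha)$, acting generically regularly on $D_\alpha$. They have the following properties.
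\begin{enumerate}
\item Let $\alpha=\beta\vee\gamma$, with $\beta,\gamma$ independent. There is a subgroup $V_\alpha^\beta\leq V_\alpha$, defined over $\acl(\alpha,\beta,D_\alpha)$, whose elements preserve $\beta\vee x$ for generic $x$ in $D_\alpha$. Restriction to the leaf $L(t|\beta)$ is an isomorphism $V_\alpha^\beta\to V_\beta$.
\item In this situation $V_\alpha=V_\alpha^\beta\oplus V_\alpha^\gamma$.
\item If $V_\alpha=0$, then $L(t|a)=L(t|a')$ for a generic point $a$ and generic $a'$ in $L(a|\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta_1,\theta_2,\ldots$ be independent elementary germs, independent from $t$ over $F$. Put $D^k=\stp(\theta_k\cdots\theta_1t/t,F)$. The ranks of these types are nondecreasing, so they are eventually constant. From then on, any elementary germ independent from $t$ carries $D^k$ onto $D^{k+1}$. By \eqref{cocycle} it also carries $D^k$ onto $D^{k+2}$. So the types themselves stabilize, at a type $D_\alpha$ preserved by these germs.

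Let $\eta,\eta'$ be independent products of sufficiently many independent elementary germs. Lemma~\ref{commute} gives
\[ \eta(\eta't)=\eta'(\eta t). \]
Thus the germ induced by $\eta$ on $D_\alpha$ is determined by $\eta t$. The same equation shows that the construction started at $\eta t$ yields $D_\alpha$ again. Since $\eta t$ is a generic realization of $D_\alpha$ over its canonical base, so is $t$. Fact~\ref{chunk} now provides $V_\alpha$. By \eqref{cocycle}, each germ $\theta(a,a',\Sigma)$ preserves $D_\alpha$ and commutes with the generic elements of $V_\alpha$. It therefore induces an element of $V_\alpha$.

For (1), call $\theta(a,a',\Sigma)$ a \emph{$\beta$-germ} if $a'$ is generic in $L(a|\beta)$. Put $y=\pi_a^{-1}(t)$ and $y'=\pi_{a'}^{-1}(t)$. For generic $x$ in $L(t|\beta)$, form $x+y$ in $L(t|\beta\vee a)$, and write it as $x'+y'$. By (M), this point is both $\pi_a^{-1}(x)$ and $\pi_{a'}^{-1}(x')$. So a $\beta$-germ restricts on $L(t|\beta)$ to an elementary germ for $\beta$.

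Take a long product of independent $\beta$-germs. It induces an element $v$ of $V_\alpha$, and its restriction induces a generic element $v'$ of $V_\beta$. Since $vt=v't$, each of $v,v'$ determines the other over $t$. This correspondence respects products. Hence the type of $v$ is the generic type of a subgroup $V_\alpha^\beta$ isomorphic to $V_\beta$. That type involves $t$ only through $D_\alpha$.

For (2), a generic $a''$ in $L(a|\alpha)$ is reached by first choosing $a'$ generic in $L(a|\beta)$, and then $a''$ generic in $L(a'|\gamma)$. So an elementary germ is the product of a $\beta$-germ and a $\gamma$-germ, and $V_\alpha=V_\alpha^\beta+V_\alpha^\gamma$. An element of both summands preserves $\beta\vee x$ and $\gamma\vee x$ for generic $x$. By (M) it fixes $x$, so it is trivial.

For (3), an elementary germ now fixes $t$. Thus $\pi_a^{-1}(t)=\pi_{a'}^{-1}(t)$, and this point is generic in both leaves.
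\end{proof}

From now on $t$ is added to the parameters, and all flats are taken independent from it. We identify $V_\beta$ with $V_\alpha^\beta$. These identifications come from restricting germs, so they are compatible with one another.

Suppose that $u$ and $u'$ are points, each independent from $\alpha$, with $\alpha\vee u=\alpha\vee u'$. Then $V_u$ and $V_{u'}$ are both complements to $V_\alpha$ in $V_{\alpha\vee u}$. So $V_{u'}$ is the graph of a definable homomorphism $V_u\to V_\alpha$, which we call its \emph{graph map}.

Let $c,w$ be independent points. For generic $p$ in $L(c|w)$, let $\varphi_p\colon V_c\to V_w$ be the graph map of $V_p$. Let $\Phi(c,w)$ be the stationary type of $\varphi_p$. Let $S(c,w)$ be the connected component of the stabilizer of this type under addition. It is a definable group of homomorphisms from $V_c$ to $V_w$.

\begin{lemma}\label{stab}
Let $(c,w,d)$ and $(c,w',d)$ be independent triples of points with $d\vee w=d\vee w'$. Let $\chi\colon V_w\to V_d$ be the graph map of $V_{w'}$. If $\varphi$ is generic in $\Phi(c,w)$, then $(1+\chi)\varphi$ is generic in $\Phi(c,w')$, and $\chi\varphi$ stabilizes $\Phi(c,d)$. In particular,
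\[ S(c,w')=(1+\chi)S(c,w),\qquad\chi S(c,w)\leq S(c,d). \]
\end{lemma}

\begin{proof}
Use Lemma~\ref{product} with $c$ in place of $t$. Write a generic $y$ in $L(c|d\vee w)$ as $x+p$ with respect to $(d,w)$, and as $x'+p'$ with respect to $(d,w')$. We have $V_y\leq V_x\oplus V_w$ and $V_y\leq V_p\oplus V_d$. So the graph map of $V_y$ is $\varphi_x+\varphi_p$. For the same reason it is $\varphi_{x'}+\varphi_{p'}$. Comparing components in $V_d\oplus V_w$ gives
\[ \varphi_{p'}=(1+\chi)\varphi_p,\qquad\varphi_{x'}=\varphi_x-\chi\varphi_p. \]
The points $p$ and $p'$ are interdefinable, so both $x$ and $x'$ are generic over $p$. This proves the first assertions. Finally, every element of $S(c,w)$ is a difference of two realizations of $\Phi(c,w)$, each generic over $(c,w,w',d)$.
\end{proof}

\section{Proof of the Linearity Theorem}\label{sec:proof}

Add a further generic point $c$ to the parameters. For generic $u\in W$ we abbreviate the point $B\vee u$ to $u$ in expressions such as $V_u$ and $L(t|u)$.

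A \emph{move} is a pair $(d,r)$, with $d\in W$ generic and $r$ generic in the group $d$. We usually denote it by $r$, and call $d$ its \emph{direction}. If $u$ is generic over the move, then so is $ru$, and $d\vee ru=d\vee u$. Let $\lambda_r\colon V_u\to V_d$ be the graph map of $V_{ru}$, and put
\[ \hat r=1+\lambda_r\colon V_u\to V_{ru}. \]
Let $U_u\leq V_u$ be the sum of the images of the elements of $S(c,u)$. This is a connected definable subgroup. By Lemma~\ref{stab},
\begin{equation}\label{Uinv}
\hat rU_u=U_{ru},\qquad\lambda_rU_u\leq U_d.
\end{equation}

Simplicity will enter through the following observation.

\begin{claim}\label{constant}
Suppose that a definable map assigns to each generic $u\in W$ a stationary type $N_u$ of points $t'$ with $u\vee t'=u\vee t$. Then $N_u=\{t\}$ under either of the following assumptions.
\begin{enumerate}
\item $N_{gu}=N_u$ for independent generic $g$ and $u$, where $g$ realizes some conjugation-invariant stationary type of nontrivial elements.
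\item $N_u$ depends only on the point $B\vee u$, and $N_p=N_u$ for generic $d$ and generic $p$ in $L(u|d)$.
\end{enumerate}
\end{claim}

\begin{verification}
The elements $g$ such that $N_{gu}=N_u$ for generic $u$ form a definable subgroup. In case (1) this subgroup is $G$, by Fact~\ref{generic}. So $N_u=N_{u'}$ for independent $u,u'$. A generic realization $t'$ then satisfies $t'\leq(t\vee u)\wedge(t\vee u')=t$, whence $t'=t$.

In case (2), $N_u$ is algebraic over $(d,d\vee u)$. Hence $N_{ru}=N_{r'u}$ for independent generic $r,r'\in d$. So (1) holds with $g=r'r^{-1}$.
\end{verification}

We shall apply this claim to three families of connected subgroups of $V_u$. They are $V_u$ itself, $U_u$, and the subgroup $U_u'$ generated by the images of the differences of realizations of $\Phi(c,u)$.

Each is constructed from the subgroups $V_\alpha^\beta$. Its copy in $V_\alpha$, for a flat $\alpha$ having $c\vee u$ as a summand, is therefore defined over $\acl(\alpha,c,u,D_\alpha)$. Over this set $t$ is generic in $D_\alpha$. Consequently, for generic $v$ in the subgroup, $vt$ is a point, and its type $N_u$ does not depend on $\alpha$. Subgroups which coincide inside some $V_\alpha$ give the same type, and only the zero subgroup gives $\{t\}$.

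\begin{claim}\label{nonzero}
$U_u\neq0$.
\end{claim}

\begin{verification}
First, $V_u\neq0$. Otherwise Proposition~\ref{groups}(3) would let us apply Claim~\ref{constant}(2) to $N_u=L(t|u)$, which has rank $e\geq1$.

Suppose that $U_u=0$, so that $S(c,u)=0$ for generic $u$. By Lemma~\ref{stab}, $\lambda_r\varphi$ lies in a finite set as $\varphi$ runs generically over $\Phi(c,u)$. It is therefore constant, and $\lambda_rU_u'=0$. The same lemma gives $U_{ru}'=\hat rU_u'=U_u'$. By Claim~\ref{constant}(1) we have $U_u'=0$.

This means that $V_p=V_{p'}$ for independent $p,p'$ in a generic leaf. Claim~\ref{constant}(2) now gives $V_u=0$, a contradiction.
\end{verification}

For $v\in U_u$, let $\iota_u(v)$ be the germ, at a generic move $(d,r)$, of the function
\[ (d,r)\longmapsto\lambda_r(v)\in U_d. \]
These germs lie in a common abelian group, and $\iota_u$ is a definable homomorphism into it.

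\begin{claim}\label{additive}
If $(d,r)$ is a move, $u$ is generic over it, and $v\in U_u$, then
\[ \iota_{ru}(\hat rv)=\iota_u(v)+\iota_d(\lambda_rv). \]
\end{claim}

\begin{verification}
Take a generic move $(d',r')$ and work in $V_{u\vee d\vee d'}$. The two elements
\[ \hat r'(\hat rv)\qquad\text{and}\qquad\hat r'v+\hat r'(\lambda_rv) \]
are congruent to $\hat rv$ modulo $V_{d'}$. Conjugating the equality $ru\vee d=u\vee d$ by $r'$, before joining with $B$, shows that both elements lie in $V_{r'u\vee r'd}$. This group meets $V_{d'}$ trivially, so they are equal. Subtracting $\hat rv=v+\lambda_rv$ gives the required identity at $(d',r')$.
\end{verification}

\begin{claim}\label{finite}
The sums
\[ M=\sum_u\iota_u(U_u),\qquad E=\sum_u\iota_u\circ S(c,u), \]
taken over generic $u\in W$, are connected definable groups. They are unchanged if $u$ is required to be generic over further parameters.
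\end{claim}

\begin{verification}
Choose independent moves $(d_1,r_1),(d_2,r_2),\ldots$. The rank of $r_k\cdots r_1$ over the directions is nondecreasing in $k$. Once it is constant, the left stabilizer of the type of this product contains a generic member of $W$, and so equals $G$. Thus for some $k$ the product $g=r_k\cdots r_1$ is generic in $G$ over $d_1,\ldots,d_k$.

Let $u_0$ be generic over these moves. Repeated use of \eqref{Uinv} and Claim~\ref{additive} gives
\[ \iota_{gu_0}(U_{gu_0})\leq\iota_{u_0}(U_{u_0})+\sum_i\iota_{d_i}(U_{d_i}). \]
Since $gu_0$ is generic over $(u_0,d_1,\ldots,d_k)$, Fact~\ref{generic}(2) applies to $M$. For $E$ the argument is the same, because Lemma~\ref{stab} and Claim~\ref{additive} give
\[ \iota_{ru}\circ S(c,ru)\leq\iota_u\circ S(c,u)+\iota_d\circ S(c,d).\qedhere \]
\end{verification}

Let $(d,r)$ be a move. Evaluation of germs at $(d,r)$ is a generic homomorphism from $M$ to $U_d$. It extends to a definable homomorphism $\Lambda_r\colon M\to U_d$. Put $\rho_r=1+\iota_d\Lambda_r$. For $u$ generic over the move, we have $\Lambda_r\iota_u=\lambda_r$ on $U_u$. Claim~\ref{additive} then gives
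\begin{equation}\label{action}
\rho_r\iota_u(v)=\iota_{ru}(\hat rv)\qquad(v\in U_u).
\end{equation}
In particular, $E$ is invariant under left composition with $\rho_r$.

More generally, let $g$ be a word in moves whose directions lie in a generic set $A$ with $|A|\leq4$. Let $\rho_g$ be the corresponding product. For generic $u$, iterating \eqref{action} gives
\[ \rho_g\iota_u(v)=\iota_{gu}(\hat gv), \]
where $\hat gv$ is the unique element of $V_{gu}$ congruent to $v$ modulo $V_{\bigvee A}$. Moreover $\hat gv=v+\Lambda_g\iota_u(v)$, where $\Lambda$ is extended to words by
\begin{equation}\label{words}
\Lambda_{gg'}=\Lambda_g\rho_{g'}+\Lambda_{g'}.
\end{equation}

The uniqueness of $\hat gv$ has two consequences. First, for fixed $d$, the map $r\mapsto\rho_r$ respects inverses and generic products. It therefore extends to a definable action of the connected group $d$ on $M$. Second, for independent moves $(d,r)$ and $(d',r')$,
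\begin{equation}\label{conj}
\rho_r\rho_{r'}\rho_r^{-1}=\rho_{rr'r^{-1}},
\end{equation}
where the move on the right has direction $rd'$. Indeed, both $\rho_r\rho_{r'}$ and $\rho_{rr'r^{-1}}\rho_r$ send $\iota_u(v)$ to the image under $\iota_{rr'u}$ of the element congruent to $v$ modulo $V_{d\vee d'}$.

\begin{claim}\label{noncomm}
For independent moves $r,r'$, the automorphisms $\rho_r$ and $\rho_{r'}$ do not commute.
\end{claim}

\begin{verification}
Suppose that they do. Let $w$ be the commutator word in $r,r'$, and let $w'$ be an independent copy of it. Then $\rho_w=\rho_{w'}=1$. By \eqref{words},
\[ \Lambda_{ww'}=\Lambda_w+\Lambda_{w'}=\Lambda_{w'w}. \]
Hence $U_{ww'u}=U_{w'wu}$ for generic $u$.

Since $G$ has trivial center, Fact~\ref{generic}(3) shows first that $w\neq1$, and then that $g=ww'w^{-1}w'^{-1}\neq1$. The type of $g$ is stationary and conjugation-invariant, and $U_{gu}=U_u$ for generic $u$. Claim~\ref{constant}(1) gives $U_u=0$, contrary to Claim~\ref{nonzero}.
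\end{verification}

Let $\hat G$ be the group of automorphisms of $M$ generated by the $\rho_r$. Let $I$ be the ring of endomorphisms spanned by the elements $\gamma-1$, for $\gamma\in\hat G$.

\begin{claim}\label{ring}
$I$ is a connected definable ring, acting definably on $M$.
\end{claim}

\begin{verification}
The images of the elements of $E$ are connected and generate $M$. So finitely many of them, say those of $\varphi_1,\ldots,\varphi_k$, already generate $M$. Writing $\bar\varphi=(\varphi_1,\ldots,\varphi_k)$, we obtain an additive embedding $a\mapsto a\bar\varphi$ of $I$ into $E^k$.

For each generic $d$, the subgroup $[d,\bar\varphi]$ of $E^k$ is connected and definable, by Zilber's theorem. The image of $I$ is the sum of the $\hat G$-translates of these subgroups, so it is connected and definable. The action on $M$, and with it the multiplication, is defined by
\[ a\Bigl(\sum_i\varphi_i(v_i)\Bigr)=\sum_i(a\varphi_i)(v_i).\qedhere \]
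\end{verification}

We can now finish. Let $\Gamma\leq(1+I)^\times\times G$ be generated by the pairs $(\rho_r,r)$. It is generated by connected definable subgroups, so it is definable. It projects onto both $\hat G$ and $G$. By \eqref{conj}, if $(\gamma,g)\in\Gamma$ and $r'$ is a generic move, then
\[ \gamma\rho_{r'}\gamma^{-1}=\rho_{gr'g^{-1}}. \]

The set of $g$ with $(1,g)\in\Gamma$ is a normal subgroup of $G$. If it were all of $G$, the last formula and \eqref{conj} would contradict Claim~\ref{noncomm}. It is therefore trivial, and $\Gamma$ is the graph of a definable surjection $\hat G\to G$. An element of the kernel centralizes the generic $\rho_{r'}$, and these generate $\hat G$. So $\hat G$ is a central extension of $G$.

By Fact~\ref{rings}, $\hat G$ maps definably into a finite product of groups $\GL_{n_j}(K_j)$, with nilpotent kernel. As $\hat G$ is not solvable, its image $\hat G_j$ in one of the factors is nonabelian. Simplicity of $G$ gives $\hat G_j/Z(\hat G_j)\cong G$, definably. Conjugation on the linear span of $\hat G_j$ is now a faithful definable representation of $G$ over $K_j$. This proves the Linearity Theorem. \qed

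\subsection{The Small Class Theorem}\label{sec:deduction}

Put $\omega=\rk G-\rk C_G(R)$ and $b=\lceil N/\omega\rceil-2$. Let $P$ be a maximal proper connected definable subgroup containing $C_G^\circ(R)$, and let $X=G/P$. Then $X$ is virtually primitive, and both $X$ and $G/N_G(R)$ have rank at most $\omega$.

Suppose that a subgroup $H$ generated by $b$ conjugates of $R$ has a generic orbit on $X$. An element of $C_G(H)$ which fixes one point of this orbit fixes all of it. Such an element is trivial, because the elements fixing a generic point of $X$ form a proper normal subgroup. Thus $C_G(H)$ acts freely on the orbit, and
\[ N-b\omega\leq\rk C_G(H)\leq\omega. \]
This contradicts the choice of $b$. So hypothesis (2) of the Linearity Theorem holds.

We also obtain the bound quoted in the introduction. If adding a generic conjugate to $A$ does not increase $o(H_A)$, then $\ov{H_A}=G$, and $H_A$ has a generic orbit. Hence $b\leq\rk X-1\leq\omega-1$, and $N\leq(b+2)\omega\leq\omega(\omega+1)$.

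Now assume $\omega\leq N^{21/40}$, and put $\kappa=\lceil\omega/b\rceil$. For large $N$ we have
\[ b\geq N^{19/40}-2,\qquad\kappa\leq3N^{2/40}, \]
so that $b\geq10^{15}\kappa^9$. The Linearity Theorem gives conclusion (1).

Under the hypotheses of conclusion (2), $G$ is algebraic by Fact~\ref{linear}. As $C_G(R)$ is a proper closed subgroup, $\omega\geq\rk K$. Therefore $\dim G=N/\rk K\geq N^{19/40}$. This exceeds $248$ when $N$ is large, so $G$ is classical. \qed

\medskip

For the Odd Type Corollary, first take $R$ to be the definable hull of the given $2$-torus. Next suppose that an involution $i$ inverts an element $x$ of infinite order. Take $R$ to be the connected component of the definable hull of $\gen{x^2}$. Then $C_G(R)$ contains $C_G(i)\cap C_G(i^x)$, so its corank is at most twice that of $C_G(i)$. \qed

\end{document}
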